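\documentclass{amsart}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Three-manifolds without conjugate points: topology and divergence of geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed $3$-manifolds admit a Riemannian metric without conjugate points, apart from one explicit borderline family. They are the flat manifolds and the aspherical manifolds whose fundamental group contains a closed surface group of genus at least two. We also construct a closed $3$-manifold without conjugate points whose universal cover is not quasi-convex and whose geodesic rays do not diverge uniformly.
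\end{abstract}

\maketitle

\section{Introduction}

Manifolds are connected and metrics are $C^\infty$. Gulliver \cite{Gu} showed that a closed manifold without conjugate points can have focal points. Dibble \cite{D} used this to make the convexity radius arbitrarily small compared with the injectivity radius. Their examples are local modifications of hyperbolic metrics, so they leave two basic questions open. Which manifolds carry metrics without conjugate points? Does any convexity survive at large scales?

\subsection*{Previous results}
The closed $3$-manifolds with nonpositively curved metrics are known, by geometrization and the work of Leeb \cite{L} and Buyalo--Kobel'ski\u{\i} (see \cite{BS}). Ivanov and Kapovitch \cite{IK} proved that exactly the same manifolds admit metrics without focal points. For metrics without conjugate points, the obstructions of \cite{CS,IK} reduce the problem to graph manifolds. Recently OpenAI \cite{O} constructed such a metric on a particular two-piece graph manifold that has no nonpositively curved metric. To our knowledge this was the only graph manifold without a nonpositively curved metric for which the question had been decided.

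Geodesic rays in the universal cover $\widetilde M$ \emph{diverge uniformly} if, for all $\varepsilon,D>0$, there is $T$ such that unit-speed rays leaving a point at an angle greater than $\varepsilon$ are at distance at least $D$ at all times $t\ge T$. The cover is \emph{quasi-convex} if the Hausdorff distance between two geodesic segments is bounded by an affine function of the distances between their endpoints. Both properties hold for closed surfaces without conjugate points, where divergence is due to Green \cite{Gr}, and for closed manifolds without focal points. In general they are imposed as hypotheses. Whether uniform divergence always holds is recorded as open in \cite[\S2]{PR}.

\subsection*{New results}
A \emph{surface group} is the fundamental group of a closed orientable surface of genus at least two. Call a $3$-manifold \emph{exceptional} if it is finitely covered by the mapping torus of a nonempty product of Dehn twists, all of the same handedness, about disjoint essential curves in such a surface.

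\begin{main}\label{A}
Let $M$ be a closed $3$-manifold. If $M$ has a metric without conjugate points, then either $M$ has a flat metric, or $M$ is aspherical and $\pi_1M$ contains a surface group. The converse holds for every non-exceptional $M$.
\end{main}

We do not decide whether exceptional manifolds have metrics without conjugate points.

For graph manifolds the criterion is a finite computation. Section~\ref{graph} recalls a symmetric rational matrix $\cA$, which is read off from the gluing maps of a suitable finite cover. Let $\lambda$ be its least eigenvalue.

\begin{main}\label{B}
Let $M$ be a closed graph manifold. If $\lambda<0$, then $M$ has a metric without conjugate points. If $\lambda>0$, or if $\lambda=0$ and $M$ is not exceptional, then it has none.
\end{main}

Our last theorem answers the second question.

\begin{main}\label{C}
There are a closed Riemannian $3$-manifold $M$ without conjugate points, constants $\varepsilon,D>0$, and unit-speed geodesics $c_N^\pm\colon[0,t_N]\to\widetilde M$, $N\ge1$, such that $c_N^+$ and $c_N^-$ leave the same point at an angle greater than $\varepsilon$, and
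\[
d\big(c_N^+(t_N),c_N^-(t_N)\big)\le D,\qquad
\max_{0\le t\le t_N}d\big(c_N^+(t),c_N^-(t)\big)\longrightarrow\infty .
\]
Hence geodesic rays in $\widetilde M$ do not diverge uniformly, and $\widetilde M$ is not quasi-convex.
\end{main}

Products with flat tori give such examples in every dimension at least three. Ruggiero \cite{R} proved that continuous dependence of horospheres on their normal vectors implies uniform divergence, so that continuity fails too.

The idea of joining product pieces by torus-invariant necks with concave inverse metric appears in \cite{O}. There the neck is close to a flat one and the proof uses a small parameter. Our main tool, Proposition~\ref{ncp}, shows that after a suitable choice of the transverse coordinate no smallness is needed. This lets the construction meet the obstruction.

\section{Necks}

A \emph{neck} is $[s_-,s_+]\times\R^2$, or its quotient by a lattice in $\R^2$, with a metric
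\begin{equation}\label{neck}
g=\Lambda^2(\det G_s)^2\,ds^2+G_s(dx,dx),\qquad G_s=Q_s^{-1}.
\end{equation}
Here $\Lambda>0$ is a constant, and $Q_s$ is a smooth path of positive definite matrices with $Q''\le0$. We also require, for some constants $\gamma_1,\gamma_2$ and $\mu>0$, that
\[
Q_s=\begin{pmatrix}1&\gamma_1\\ \gamma_1&\mathrm{const}+\mu s\end{pmatrix}\ \text{near }s_-,\qquad
Q_s=\begin{pmatrix}\mathrm{const}-\mu s&\gamma_2\\ \gamma_2&1\end{pmatrix}\ \text{near }s_+ .
\]
The class of necks is preserved by $(s,x_1,x_2)\mapsto(-s,x_2,x_1)$.

Near $s_-$, put $y=\sqrt{\det Q}$, $\xi=x_2-\gamma_1x_1$ and $R=2\Lambda/\mu$. Then
\begin{equation}\label{end}
g=dx_1^2+\frac{R^2dy^2+d\xi^2}{y^2}.
\end{equation}
This is the product of a line and a hyperbolic cusp of curvature $-1/R^2$. The unit field $f=(1,\gamma_1)$ is parallel there.

We have $G'=-GQ'G$, so $G'\le0$ near $s_-$ and $G'\ge0$ near $s_+$. Moreover
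\begin{equation}\label{convex}
G''=2GQ'GQ'G-GQ''G\ge0 .
\end{equation}

\begin{prop}\label{ncp}
Suppose a closed Riemannian $3$-manifold has nonpositive sectional curvature outside the interiors of finitely many disjoint necks. Then it has no conjugate points.
\end{prop}

\begin{proof}
Let $c$ be a complete unit-speed geodesic and $V$ a compactly supported smooth normal field along $c$. Dots denote (covariant) derivatives in $t$, primes denote derivatives in $s$, and $\cR$ is the Jacobi operator. It suffices to show that
\[
\iota(V)=|\dot V|^2-\langle\cR V,V\rangle
\]
has nonnegative integral, because the index form takes negative values on any interval containing two conjugate points in its interior. Outside the open necks $\iota(V)\ge0$. So let $J$ be a maximal open interval that $c$ spends in the interior of a neck. We show that $\int_J\iota(V)\ge0$.

On $J$ the \emph{momentum} $p=G\dot x$ is constant. Put $q(s)=Q_s(p,p)$, a concave function, and $z=-\Lambda(\det G)\dot s$. The geodesic equations give
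\begin{equation}\label{geo}
\dot x=Qp,\qquad z^2=1-q,\qquad \dot z=\frac{q'}{2\Lambda\det G}.
\end{equation}
Each constant vector $X\in\R^2$ is a Killing field, so $X^\perp=X-p(X)\dot c$ is a normal Jacobi field. These Killing fields commute, so the Wronskian of any two fields $X^\perp$ vanishes.

\smallskip
\emph{Case 1: $z$ has no zero in $J$.} The fields $Y_i=\partial_{x_i}^\perp$ form a normal frame with $\langle Y_i,Y_j\rangle=G_{ij}-p_ip_j$. Writing $V=a_1Y_1+a_2Y_2$ gives
\[
\iota(V)=|\dot a_1Y_1+\dot a_2Y_2|^2+\frac{d}{dt}\Big(\tfrac12\dot s\,G'(a,a)\Big).
\]
The expression in parentheses is nonpositive just after $c$ enters the neck and nonnegative just before it leaves. It vanishes near an infinite end of $J$. This proves the claim.

\smallskip
\emph{Case 2: $z$ and $q'$ vanish at the same time.} Then $s$ is constant and $J=\R$. By concavity $q\le1$ on $[s_-,s_+]$. The closed form $p_1dx_1+p_2dx_2$ therefore has norm at most $1$, and it equals $1$ on $\dot c$. So $c$ minimizes length in the universal cover of the neck, and the claim follows.

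\smallskip
\emph{Case 3: $z(0)=0$ and $q'(s(0))\ne0$.} By symmetry assume $q'(s(0))>0$. Then $q'$ is positive and nonincreasing on $[s_-,s(0)]$. Hence $J=(-T,T)$, the function $s(t)$ is even, and $s(\pm T)=s_-$. By \eqref{geo}, $z$ is an odd, increasing, smooth coordinate on $[-T,T]$.

Let $Y=f^\perp$ and $\phi=|Y|^2=G_s(f,f)-p(f)^2$. Near $s_-$ the function $\phi$ is constant, and it is positive because $z(T)\ne0$. By \eqref{convex}, $\phi$ is positive and nondecreasing in $s$ throughout.

We first reduce to a scalar problem, as in Wilking's transverse Jacobi equation \cite{W}. Let $\nu$ be a unit field orthogonal to $\dot c$ and $Y$. Put $\omega=\langle\dot Y,\nu\rangle/|Y|$ and $\kappa=\langle\cR\nu,\nu\rangle+3\omega^2$. For $V=aY+b\nu$, the relations $\ddot Y=-\cR Y$ and $\dot\nu=-\omega Y/|Y|$ give
\begin{equation}\label{split}
\iota(V)=\big(|Y|\dot a-2\omega b\big)^2+\dot b^2-\kappa b^2
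+\frac d{dt}\langle\dot Y,\,a^2Y+2ab\nu\rangle .
\end{equation}
Since $f$ is parallel near $s_-$, we have $\dot Y(\pm T)=0$. It remains to prove that
\begin{equation}\label{scalar}
\int_{-T}^T(\dot b^2-\kappa b^2)\,dt\ge0\qquad\text{for every smooth }b.
\end{equation}

Write the Jacobi field $\partial_{x_2}^\perp$ as $a_0Y+j\nu$. Its Wronskian with $Y$ is $|Y|(|Y|\dot a_0-2\omega j)$, and this vanishes. The Euler--Lagrange equation of \eqref{split} in $b$ then gives $\ddot j+\kappa j=0$. Computing the volume spanned by $\dot c,f,\partial_{x_2}$ gives, for a suitable sign of $\nu$,
\[
j=z\sqrt{\det G/\phi}.
\]
By \eqref{geo},
\[
\frac{dt}{j^2}=2\Lambda\,\psi\,\frac{dz}{z^2},\qquad\text{where }\psi=\frac{\phi}{q'}.
\]
The factor $\det G$ has cancelled. This is the purpose of the coefficient of $ds^2$ in \eqref{neck}.

The function $\psi$ is positive and nondecreasing in $s$. As a function of $z$ it is therefore smooth, even, and nonincreasing for $z\ge0$. Define the smooth even functions
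\[
\Psi(z)=\psi(z)-z\int_0^z\frac{\psi_z(\zeta)}{\zeta}\,d\zeta,\qquad
k=\Psi\sqrt{\det G/\phi}.
\]
We have $(k/j)_z=(\Psi/z)_z=-\psi/z^2$. By reduction of order, $\ddot k+\kappa k=0$ for $t\neq0$, and hence everywhere.

For $z\ge0$ we have $\Psi_z=-\int_0^z\psi_z(\zeta)\zeta^{-1}d\zeta\ge0$. Thus $k>0$. Near $t=T$ the function $\phi$ is constant and $\det G$ increases with $t$. So $\dot k(T)\ge0$ and $\dot k(-T)\le0$. Finally,
\[
\int_{-T}^T(\dot b^2-\kappa b^2)\,dt
=\int_{-T}^T\Big(\dot b-\frac{\dot k}{k}b\Big)^2dt+\Big[\frac{\dot k}{k}b^2\Big]_{-T}^T\ge0 ,
\]
which is \eqref{scalar}.
\end{proof}

\begin{lemma}\label{exist}
For any finite family of pairs $(\gamma_1,\gamma_2)\in(-1,1)^2$ there are paths $Q$ defining necks with these constants and a common $\mu$. The construction commutes with sign changes of the $x_i$ and with $(s,x_1,x_2)\mapsto(-s,x_2,x_1)$.
\end{lemma}

\begin{proof}
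Choose $\delta>0$ with $\gamma_i^2<1-\delta$ for all the pairs, and let $\mu=\delta+4/\delta$. On $[-\frac12,\frac12]$ take the affine path
\[
\text{from }\begin{pmatrix}1&\gamma_1\\ \gamma_1&1-\delta\end{pmatrix}
\text{ to }\begin{pmatrix}1-\delta&\gamma_2\\ \gamma_2&1\end{pmatrix}.
\]
Extend it continuously, with slope $\operatorname{diag}(0,\mu)$ on the left and $\operatorname{diag}(-\mu,0)$ on the right. At each corner the slope drops by a matrix with diagonal entries $\delta$ and $4/\delta$, in some order, and off-diagonal entries $\pm(\gamma_2-\gamma_1)$. This matrix is positive definite, so the path is concave.

Choose $\eta>0$ so that all the paths are positive definite for $|s|\le\frac12+3\eta$. Convolve with a fixed smooth even probability density supported in $(-\eta,\eta)$, and restrict to $|s|\le\frac12+2\eta$.
\end{proof}

\section{Graph manifolds}\label{graph}

A \emph{graph manifold} here is a closed aspherical non-geometric $3$-manifold all of whose geometric pieces are modelled on $\HH^2\times\R$. Call it \emph{simple} if it is oriented and is glued from blocks $M_v=F_v\times S^1$, with $F_v$ orientable and $\chi(F_v)<0$, so that the two fibers on each gluing torus are independent in homology. Every graph manifold has a simple finite cover, and finite covers of simple ones are simple. We follow the notation of \cite[\S\S1--2]{BS}.

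Let $M$ be simple, and orient the fiber $f_v$ of each block. Each boundary torus $T_w$ of $M_v$ corresponds to an oriented edge $w\in\partial v$ of the dual graph, running from $w^-=v$ to a vertex $w^+$. The reverse edge is $-w$. Let $f_w,f_{-w}\in H_1(T_w)$ be the fibers of $M_{w^-}$ and $M_{w^+}$. Let $b_w$ be the intersection number of $f_{-w}$ with $f_w$ on $\partial M_{w^-}$. Then $b_w=b_{-w}\ne0$.

In $H_1(M_v;\R)$ the classes $f_v$ and $f_{-w}$, $w\in\partial v$, satisfy exactly one linear relation,
\begin{equation}\label{charge}
\sum_{w\in\partial v}\frac{f_{-w}}{b_w}=k_vf_v .
\end{equation}
This defines the \emph{charge} $k_v$. The symmetric matrix $\cA$ is given by
\[
(\cA a)_v=|k_v|a_v-\sum_{w\in\partial v}\frac{a_{w^+}}{|b_w|}.
\]
In Theorem~\ref{B}, $\lambda$ is the least eigenvalue of $\cA$ for any chosen simple finite cover.

Consider collections of classes $l_v\in H^1(M_v;\R)$ with $a_v:=l_v(f_v)>0$ for all $v$. Write $l_w$ for the restriction of $l_{w^-}$ to $T_w$. The collection is \emph{compatible} if
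\begin{equation}\label{compat}
|l_w(f_{-w})|\le a_{w^+}\qquad\text{for all }w,
\end{equation}
and $l_w=\pm l_{-w}$ whenever equality holds for both $w$ and $-w$. It is \emph{strict} if all the inequalities \eqref{compat} are strict.

We use Neumann's criterion for immersed surfaces \cite{N}, in the form given by Buyalo and Svetlov \cite[Theorem 2.3 and the equivalence $\mathrm{(I)}\Leftrightarrow\mathrm{(HI)}$]{BS}:
\begin{equation}\label{NBS}
\pi_1M\text{ contains a surface group}\iff M\text{ has a compatible collection.}
\end{equation}
Their statement concerns $\pi_1$-injective immersions. This is equivalent, since every map of a closed orientable surface to $M$ is homotopic to an immersion.

\begin{lemma}\label{linear}
Let $M$ be simple.
\begin{enumerate}
\item If $\lambda<0$, there is a strict collection.
\item If $\lambda\ge0$ and there is a compatible collection, then $\lambda=0$, the collection satisfies $l_w=\pm l_{-w}$ for all $w$, and $M$ is exceptional.
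\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Perron--Frobenius theorem, $\lambda$ has an eigenvector $a$ with positive entries. Since $(\cA a)_v<0$, the numbers
\[
t_v=k_va_v\Big/\sum_{w\in\partial v}\frac{a_{w^+}}{|b_w|}
\]
lie in $(-1,1)$. The values $l_v(f_v)=a_v$ and $l_v(f_{-w})=t_v\operatorname{sign}(b_w)a_{w^+}$ respect \eqref{charge}. They are therefore realized by a class $l_v$, and the resulting collection is strict.

(2) Applying $l_v$ to \eqref{charge} gives $(\cA a)_v\le0$ for all $v$. As $a$ is positive and $\lambda\geq0$, we get $\cA a=0$ and $\lambda=0$. Thus equality holds in \eqref{compat} for all $w$, and $l_w=\pm l_{-w}$. Also, for each $v$ the numbers $l_w(f_{-w})/b_w$, $w\in\partial v$, all have the same sign.

Pass to a cover induced by a cover of the graph of degree at most two, and reverse some of the pairs $(f_v,l_v)$, so that $l_w=l_{-w}$ for all $w$. Now $l_w(f_{-w})>0$, so the $b_w$ at each vertex have one sign. Since $b_w=b_{-w}$ and the graph is connected, all the $b_w$ have the same sign.

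The equations $l_w=l_{-w}$ are rational, so we may replace the $l_v$ by an integral solution with all $a_v>0$. These classes define fibrations of the blocks over $S^1$, transverse to the circle factors. After an isotopy they fit together into a fibration of the manifold.

Let $n$ be divisible by all the $a_v$. The $n$th power of the monodromy is the identity in each block. Across $T_w$ it twists by $n(f_{-w}/a_{w^+}-f_w/a_{w^-})$. The handedness of this twist is the sign of its intersection number with $f_w$, which is the sign of $b_w$. Hence $M$ is exceptional.
\end{proof}

\subsection*{The obstruction}
Let $M$ be any closed manifold without conjugate points, and let $1\neq\gamma\in\pi_1M$. We use the following facts from \cite[Lemmas 2.1, 2.4 and 4.1]{IK}, which extend results of \cite{CS}. The element $\gamma$ translates some geodesic $c_\gamma$ of $\widetilde M$ by its minimal displacement $|\gamma|>0$. Let
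\[
\varphi_\gamma(x)=\lim_{t\to\infty}\big(d(x,c_\gamma(t))-t\big).
\]
For $\alpha$ in the centralizer of $\gamma$, the number $h_\gamma(\alpha)=\varphi_\gamma(x)-\varphi_\gamma(\alpha x)$ does not depend on $x$. So $h_\gamma$ is a homomorphism on the centralizer. It satisfies $h_\gamma(\gamma)=|\gamma|$. Since $\varphi_\gamma$ is $1$-Lipschitz, $|h_\gamma(\alpha)|\le|\alpha|$.

\begin{prop}\label{necessary}
A simple graph manifold with a metric without conjugate points has a compatible collection.
\end{prop}

\begin{proof}
The fiber $f_v$ is central in $\pi_1M_v$. Let $l_v$ be the restriction of $h_{f_v}$ to $\pi_1M_v$. Then $a_v=|f_v|$, and \eqref{compat} holds.

Regard $\gamma=f_w$ and $\alpha=f_{-w}$ as elements of $\pi_1T_w$, and suppose that $h_\gamma(\alpha)=\sigma|\alpha|$ with $\sigma=\pm1$. The function $u=\sigma\varphi_\gamma$ is $1$-Lipschitz and drops by $|\alpha|$ under $\alpha$. Hence
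\[
u(x)-u(c_\alpha(0))\le d\big(x,c_\alpha(n|\alpha|)\big)-n|\alpha|\longrightarrow\varphi_\alpha(x)\qquad(n\to\infty).
\]
Taking $x=\beta c_\alpha(0)$ with $\beta\in\pi_1T_w$ gives $\sigma h_\gamma(\beta)\ge h_\alpha(\beta)$. Replacing $\beta$ by $\beta^{-1}$ gives equality. So $l_w=\sigma l_{-w}$.
\end{proof}

\subsection*{The construction}

\begin{prop}\label{sufficient}
If a simple finite cover of a graph manifold $M$ has a strict collection, then $M$ has a metric without conjugate points.
\end{prop}

\begin{proof}
Strict collections pull back to strict collections. We may therefore assume that the cover $\widehat M\to M$ is regular, with deck group $\Gamma$. We construct a $\Gamma$-invariant metric on $\widehat M$.

Lift the geometric decomposition of $M$, and recall that diffeomorphisms of flat tori and Klein bottles are isotopic to affine maps. This presents $\widehat M$ as a union of blocks $M_v$ and slabs $I\times T_w$ with the following properties. The blocks are finite-volume $\HH^2\times\R$ manifolds with their cusps cut off, and $\Gamma$ acts on their union by isometries. The slabs are attached by affine maps. The group $\Gamma$ acts on the slabs by maps that are affine on the tori and have the form $s\mapsto\pm s$ on $I$.

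The group $\Gamma$ also acts on collections, by pulling back and changing the sign of a class whenever the fiber is reversed. The strict collections form a convex invariant set, so by averaging there is an invariant one, $(l_v)$.

Represent $l_v$ on the untruncated block by a closed form $\theta_v$ that is invariant under the flow along the fibers and has constant coefficients in the flat torus coordinates of each cusp. To obtain it, add to a multiple of the form dual to the fibers the pullback of a closed form on the base that is a multiple of the angle form in each cusp. After averaging, $\Gamma$ permutes the $\theta_v$ up to sign. Let $g_v$ be the hyperbolic metric of the base. For every $R>0$, the metrics
\[
R^2g_v+\theta_v^2
\]
are $\Gamma$-invariant. They are locally products, and so have nonpositive curvature.

On the universal cover $H_1(T_w;\R)$ of $T_w$, put $x_1=l_w$ and $x_2=l_{-w}$. These functions take the values
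\[
(1,\gamma_1)\text{ on }f_w/a_{w^-},\qquad(\gamma_2,1)\text{ on }f_{-w}/a_{w^+}.
\]
Strictness says that $|\gamma_i|<1$. In particular $\gamma_1\gamma_2\ne1$, so $x_1,x_2$ are coordinates. Give the slabs the neck metrics of Lemma~\ref{exist}, with $\Lambda=\mu R/2$. By the symmetries in that lemma, these metrics are $\Gamma$-invariant.

In the cusp of $M_v$ belonging to $w$ we have $\theta_v=dx_1$. The form $d\xi=dx_2-\gamma_1dx_1$ vanishes on the fiber, so it is a nonzero multiple of the angle form of the base. After rescaling the height $y$, the cusp metric is therefore exactly \eqref{end}.

The horocycle $y=\sqrt{\det Q_{s_-}}$ has a length that does not depend on $R$. For large $R$ it therefore lies deep in the cusp. Cut all the cusps at these heights and attach the necks by the original affine maps. The result is a smooth $\Gamma$-invariant metric on $\widehat M$. It has no conjugate points by Proposition~\ref{ncp}, and it descends to $M$.
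\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If $\lambda<0$, use Lemma~\ref{linear}(1) and Proposition~\ref{sufficient}. If $M$ has a metric without conjugate points and $\lambda\ge0$, apply Proposition~\ref{necessary} and Lemma~\ref{linear}(2) to the simple cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
A manifold without conjugate points is aspherical, so we may assume that $M$ is aspherical. We go through the cases given by geometrization. Flat manifolds need no argument.

Suppose $M$ is modelled on $\HH^2\times\R$ or $\HH^3$, or has a hyperbolic piece. Then $M$ has a nonpositively curved metric, in the last case by \cite[Theorem 3.3]{L}. Also $\pi_1M$ contains a surface group. In the first case a finite cover is a product. Closed and cusped hyperbolic $3$-manifold groups contain surface groups by \cite{KM} and \cite{CLR}, respectively.

Suppose $M$ is modelled on $\mathrm{Nil}$, $\widetilde{\mathrm{SL}}_2$ or $\mathrm{Sol}$. Then $\pi_1M$ contains no surface group. For $\mathrm{Nil}$ and $\mathrm{Sol}$ the group is virtually solvable, and for $\widetilde{\mathrm{SL}}_2$ a surface group would force the Euler number to vanish. There is also no metric without conjugate points. In the first two geometries, a finite cover has a central element $\gamma\neq1$ that is torsion in homology, which contradicts $h_\gamma(\gamma)>0$. For $\mathrm{Sol}$, a finite cover has group $\Z^2\rtimes_\Phi\Z$ with $\Phi$ hyperbolic. For $0\ne\gamma\in\Z^2$, the sequence $h_\gamma(\Phi^n\gamma)$, $n\in\Z$, is a nonzero linear combination of the $n$th powers of the eigenvalues. It is thus unbounded, which contradicts $|\Phi^n\gamma|=|\gamma|$.

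Finally, let $M$ be a graph manifold. Containing a surface group is unaffected by passing to a simple finite cover. If $M$ has a metric without conjugate points, Proposition~\ref{necessary} and \eqref{NBS} give a surface group. Conversely, suppose $\pi_1M$ contains a surface group and $M$ is not exceptional. Then $\lambda<0$ by \eqref{NBS} and Lemma~\ref{linear}(2), and Theorem~\ref{B} applies.
\end{proof}

\subsection*{Example}
Ivanov and Kapovitch \cite[\S8]{IK} asked about gluings of two copies of $\Sigma\times S^1$, where $\Sigma$ is a torus with one boundary circle. Let $z_i$ and $f_i$ be the boundary circles and the fibers. Glue by
\[
f_2=af_1+bz_1,\qquad z_2=cf_1+dz_1,\qquad ad-bc=\pm1,\quad b\ne0 .
\]
Then $|b|\cA=\left(\begin{smallmatrix}|a|&-1\\-1&|d|\end{smallmatrix}\right)$, so $\lambda<0$ exactly when $ad=0$. The gluings with $c=0$ are exceptional. If $c\ne0$, the relation $l_w=\pm l_{-w}$ is impossible, because $l_i(z_i)=0$.

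Thus for $c\neq0$ a metric without conjugate points exists if and only if $ad=0$. A nonpositively curved metric exists if and only if $a=d=0$ \cite[Example 4.1]{L}. The manifold of \cite{O} is the case $(a,b,c,d)=(0,1,1,1)$.

\section{Proof of Theorem~\ref{C}}

We use a neck in which a long crossing divides a small change of momentum by $9/8$ in one direction and multiplies it by $9/8$ in the other. Our geodesics cross $N$ times in the first direction and then $N$ times in the second.

\subsection*{The manifold}
Choose smooth positive concave functions $A,C$ on $[-1,1]$ with
\begin{gather*}
A=1,\ C'=0.4\ \text{ near }-1;\qquad A'=-0.4,\ C=1\ \text{ near }1;\\
A(0)=0.8,\quad C(0)=0.9,\quad C'(0)=-A'(0)=0.3,\quad A''(0),\,C''(0)<0 .
\end{gather*}
Then $Q=\operatorname{diag}(A,C)$ defines a neck $[-1,1]\times\R^2/\Z^2$ with $\gamma_1=\gamma_2=0$ and $\mu=0.4$.

Fix a finite-area hyperbolic twice-punctured torus $F$, and rescale it to curvature $-1/R^2$, where $R=2\Lambda/\mu$ is large. By \eqref{end}, we can cut off the two cusps of $F\times\R/\Z$ and attach the two ends of the neck. We do so in such a way that the circle coordinate becomes $x_1$ at the \emph{left} end $s=-1$ and $x_2$ at the \emph{right} end $s=1$. The closed manifold $M$ obtained has no conjugate points, by Proposition~\ref{ncp}. In particular, all geodesics of $\widetilde M$ minimize.

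The cover $\widetilde M$ is a tree of lifted necks and lifted blocks. Each lifted block is the product of $\R$ with a hyperbolic plane from which disjoint horodiscs have been removed.

\subsection*{Crossing a block}
Fix two complete geodesics in $F$, one from the right cusp to the left cusp and one from the right cusp to itself. Call two horodiscs, or the corresponding necks, \emph{adjacent} if a lift of one of these geodesics joins their centers. The points where this lift meets the two horocycles are the \emph{feet}.

\begin{lemma}\label{connector}
Let $R$ be large. Given adjacent horodiscs $H,H'$ and angles $\vartheta,\vartheta'\in(0,\pi)$, there is a geodesic segment that leaves $H$ at angle $\vartheta$, enters $H'$ at angle $\vartheta'$, and meets no other horodisc. It depends continuously on the angles. Its endpoints are within $2R$ of the feet, measured along the horocycles.
\end{lemma}

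\begin{proof}
Rescale to curvature $-1$. Attach horodiscs, at the prescribed angles, to the ends of a segment of length $\ell$. In the hyperboloid model, their signed distance $d$ is seen to satisfy
\[
2e^d=(1+\sin\vartheta\sin\vartheta')\cosh\ell+(\sin\vartheta+\sin\vartheta')\sinh\ell\pm\cos\vartheta\cos\vartheta',
\]
where the sign depends only on the convention for measuring angles. So $d\le0$ at $\ell=0$, and $d$ increases strictly to infinity with $\ell$. Exactly one $\ell$ gives $d=d(H,H')$. A unique orientation-preserving isometry then moves the two horodiscs to $H$ and $H'$. This gives existence and continuity.

In the upper half-plane, let $H=\{y\ge1\}$ and let $H'$ be centered at $0$. A geodesic descending from height $1$ moves horizontally by at most $1$, and $H'$ has Euclidean radius less than $\frac12$. So the initial point is within $2$ of its foot. The same holds for the final point.

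By convexity the segment stays within $2$ of the geodesic joining the centers. For large $R$ the cusps are cut so deep that no other horodisc comes this close.
\end{proof}

Fix such an $R$. From now on $K$ denotes various positive constants that depend only on $M$ and the two fixed geodesics.

\subsection*{Crossing a neck}
Let $m(p)=\max_sQ_s(p,p)$, $u_*=1.7^{-1/2}$ and $p_*=(u_*,u_*)$. Then $m(p_*)=1$, and this maximum is attained only at $s=0$ and is nondegenerate.

Work in a small neighborhood of $p_*$. There the maximum is attained at a smoothly varying point $s(p)$, and
\[
v(p):=\tfrac12\nabla m(p)=Q_{s(p)}p,\qquad v(p_*)=(\alpha,\beta):=(0.8u_*,\,0.9u_*).
\]
Since $m$ is a maximum of uniformly positive definite quadratic forms, it is strongly convex. Hence
\begin{equation}\label{strong}
|v(p)-v(\tilde p)|\ge|p-\tilde p|/K .
\end{equation}

If $m(p)<1$, then by \eqref{geo} a geodesic with momentum $p$ crosses the neck in time
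\[
T(p)=\int_{-1}^1\frac{\Lambda\det G_s}{\sqrt{1-Q_s(p,p)}}\,ds .
\]
This time is strictly increasing in each of $p_1,p_2>0$. The quantity $1-Q_s(p,p)$ is comparable to $1-m(p)+(s-s(p))^2$. Therefore
\begin{equation}\label{time}
K^{-1}|\log(1-m(p))|\le T(p)\le K|\log(1-m(p))| .
\end{equation}
Also $|\dot x-v(p)|\le K|s-s(p)|\le K\sqrt{1-Q_s(p,p)}$. Integrating gives, for any two times $t,t'$ of the crossing,
\begin{equation}\label{drift}
|x(t')-x(t)-(t'-t)v(p)|\le K .
\end{equation}

\subsection*{The itinerary}
We will choose $\varepsilon$ small and then $L\geq1$ large, both independently of $N$. Let $n=2N$ and
\[
r_i=(9/8)^{\min(i,n-i)}\quad(0\le i\le n),\qquad
(\alpha_i,\beta_i)=\begin{cases}(\alpha,\beta)&i\le N,\\(\beta,\alpha)&i>N.\end{cases}
\]
Then $r_i/r_{i-1}=\beta_i/\alpha_i$ and $\sum_i r_i^{-1/2}\le K$. Put $T_0^*=0$, and $T_i^*=2Lr_i^{3/2}$ for $1\le i\le n$.

Choose successively a chain $B_0,E_1,B_1,\dots,E_n,B_n$ of lifted blocks $B_i$ and lifted necks $E_i$. We require that $E_i$ and $E_{i+1}$ be adjacent in $B_i$. We also require that the chain cross $E_i$ from left to right for $i\le N$, and from right to left for $i>N$.

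Let $\xi_i$ be the $\R$-coordinate of $B_i$. Then $(\xi_{i-1},\xi_i)$ extend to the coordinates $(x_1,x_2)$ on $E_i$ if $i\le N$, and to $(x_2,x_1)$ if $i>N$. The horocycle of $B_i$ facing $E_i$ is parametrized by $\xi_{i-1}$, and the one facing $E_{i+1}$ by $\xi_{i+1}$.

Fix $o\in B_0\cap E_1$. Choose additive constants so that $\xi_0(o)=\xi_1(o)=0$ and, for $1\le i<n$, so that $\xi_{i+1}=0$ at the foot on $B_i\cap E_{i+1}$.

Let $\xi_{i-1}=d_i$ at the foot on $E_i\cap B_i$. When choosing $E_{i+1}$ we may change $d_i$ by any integer, by applying a deck transformation that preserves $E_i$. We choose the chain so that
\begin{equation}\label{feet}
|d_i-\beta_{i-1}T_{i-1}^*-\alpha_iT_i^*|\le1\qquad(1\le i<n).
\end{equation}

For each of the two values $u_0=u_*\pm\varepsilon$, we now find a geodesic from $o$ that follows this chain and has initial $\xi_0$-momentum $u_0$.

\subsection*{Step 1: the momenta}
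Let $T_i=T_i^*+\tau_i$, where $\tau$ ranges over the box
\[
\mathcal B=\{\tau:\ \tau_0=\tau_n=0,\ \ |\tau_i|\le Lr_i\}.
\]
Thus $Lr_i^{3/2}\le T_i\le3Lr_i^{3/2}$ for $i\geq1$. Define $u_i>0$ inductively by requiring that the momentum $u_{i-1}d\xi_{i-1}+u_id\xi_i$ cross $E_i$ in time $T_i$. We claim that this is possible, and that $\zeta_i=(-1)^ir_i(u_i-u_*)$ satisfies
\begin{equation}\label{momenta}
|\zeta_i-\zeta_0|\le\varepsilon/2 .
\end{equation}

Suppose this holds up to $i-1$, so that $|u_{i-1}-u_*|\le2\varepsilon/r_{i-1}$. With $u_{i-1}$ fixed, the equation $m=1$ for the other momentum has the solution
\[
\bar u=u_*-\frac{\alpha_i}{\beta_i}(u_{i-1}-u_*)+O\big(|u_{i-1}-u_*|^2\big).
\]
By \eqref{time} and monotonicity of the crossing time, for large $L$ there is a unique $u_i$ as required. It depends continuously on $(u_{i-1},T_i)$, and $0<\bar u-u_i\le Ke^{-T_i/K}$. Hence
\[
|\zeta_i-\zeta_{i-1}|\le K\varepsilon^2/r_i+Kr_ie^{-Lr_i/K}.
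\]
For $\varepsilon$ small and then $L$ large, the sum of the right-hand sides is at most $\varepsilon/2$, uniformly in $N$. This proves \eqref{momenta}.

\subsection*{Step 2: closing the gaps}
For $\tau\in\mathcal B$ we define geodesic segments $\sigma_i\subset E_i$ and $\chi_i\subset B_i$. The segment $\sigma_i$ crosses $E_i$ with momentum $(u_{i-1},u_i)$, and $\sigma_1$ starts at $o$.

For $1\le i<n$, the segment $\chi_i$ has $\dot\xi_i=u_i$. It projects to the segment of Lemma~\ref{connector} whose angles match the final velocity of $\sigma_i$ and the initial velocity of $\sigma_{i+1}$. These angles depend only on the momenta. Since $u_*<1$, the length of $\chi_i$ is at most $K$. We translate $\chi_i$ in the $\R$-direction so that it starts at the value of $\xi_i$ where $\sigma_i$ ends. We let $\sigma_{i+1}$ start at the end of $\chi_i$.

These segments form a single geodesic provided that, for $1\le i<n$, the coordinate $\xi_{i-1}$ has the same value at the end of $\sigma_i$ and at the start of $\chi_i$.

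We estimate the difference of these two values. At the start of $\chi_i$, the coordinate $\xi_{i-1}$ is within $K$ of $d_i$. For $i\geq2$ it is within $K$ of zero at the start of $\sigma_{i-1}$, and it then changes along $\sigma_{i-1}$, $\chi_{i-1}$ and $\sigma_i$. For $i=1$ it is zero at $o$ and changes along $\sigma_1$. By \eqref{momenta}, replacing $v(p)$ by $v(p_*)$ in \eqref{drift} for $\sigma_{i-1}$ or $\sigma_i$ causes an error of at most $KLr_i^{3/2}\cdot\varepsilon/r_i$. Using \eqref{feet}, the difference is therefore
\begin{equation}\label{gap}
\beta_{i-1}\tau_{i-1}+\alpha_i\tau_i+e_i(\tau),\qquad |e_i(\tau)|\le K\big(1+\varepsilon Lr_i^{1/2}\big),
\end{equation}
where $e_i$ is continuous on $\mathcal B$.

Given $\tau\in\mathcal B$, define $\hat\tau$ by $\hat\tau_0=\hat\tau_n=0$ and
\[
\beta_{i-1}\hat\tau_{i-1}+\alpha_i\hat\tau_i=-e_i(\tau)\qquad(1\le i<n).
\]
In terms of $\eta_i=\beta_i\hat\tau_i/r_i$, this says that $\eta_{i-1}+\eta_i=-e_i(\tau)/r_{i-1}$. Since $\sum r_i^{-1/2}\le K$, we get
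\[
|\hat\tau_i|\le K(1+\varepsilon L)r_i .
\]
For $\varepsilon$ small and $L$ large this is at most $Lr_i$. So $\tau\mapsto\hat\tau$ is a continuous self-map of $\mathcal B$, and Brouwer's theorem gives a fixed point. At a fixed point all the differences \eqref{gap} vanish.

We have obtained geodesics $c_N^\pm$ from $o$, one for each of $u_0=u_*\pm\varepsilon$. Fix $\varepsilon$ and $L$ from now on.

\subsection*{Step 3: comparing the two geodesics}
The components of $\dot c_N^\pm(0)$ along the unit vector $\partial_{\xi_0}$ are $u_*\pm\varepsilon$. So the initial angle is at least $2\varepsilon$.

Both geodesics leave $E_n$ at points with $|\xi_{n-1}|,|\xi_n|\le KL$, because $T_{n-1},T_n\le KL$. These two points are at distance at most $KL$. Since the geodesics minimize, their exit times also differ by at most $KL$. Let $t_N$ be the exit time of $c_N^+$, and extend or shorten $c_N^-$ to $[0,t_N]$. Then
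\[
d\big(c_N^+(t_N),c_N^-(t_N)\big)\le2KL=:D .
\]

The times at which the two geodesics enter $E_N$ differ by at most
\[
\sum_{i<N}(2Lr_i+K)\le KLr_N .
\]
Each stays in $E_N$ for a time of at least $Lr_N^{3/2}$. For large $N$ they are therefore both in $E_N$ during a common interval of length at least $\frac12Lr_N^{3/2}$.

By \eqref{momenta}, their momenta in $E_N$ differ by at least $\varepsilon/r_N$. By \eqref{strong} and \eqref{drift}, the difference of their $x$-coordinates changes during the common interval by at least
\[
\varepsilon Lr_N^{1/2}/K-K\longrightarrow\infty .
\]
All lifted necks are congruent, and the stabilizer $\Z^2$ of a lifted neck acts properly on $\widetilde M$. Hence $\max_td(c_N^+(t),c_N^-(t))\to\infty$.

Since $t_N\to\infty$, rays do not diverge uniformly. For minimizing unit-speed segments with a common initial point, $d(c_N^+(t),c_N^-(t))$ is at most twice their Hausdorff distance. So the Hausdorff distances are unbounded, and $\widetilde M$ is not quasi-convex. \qed

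\end{document}
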